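# Hodge–Riemann relations for arithmetic quotients with applications to quiver moduli and Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the arithmetic hard Lefschetz and Hodge index conjectures of Gillet and Soulé, in every codimension, for all coprime moduli spaces of representations of acyclic quivers over $\mathbb Z$. The polarization may carry any positively curved metric induced by Hermitian structures on the universal representation for which the arrows are contractions, strictly so at one point. In particular, the conjectures hold for all Grassmannians with the Plücker metric. We show that the conjectures are governed by the smallest eigenvalue of an operator on cohomology and that this eigenvalue is a concave function of the Hermitian line bundle. We then follow it across walls as the level of the momentum map varies.

## 1 Introduction

The hard Lefschetz theorem and the Hodge–Riemann relations are the basic positivity statements of projective geometry. Gillet and Soulé [GS2] proposed analogues in Arakelov theory. Let $X$ be a regular projective flat scheme over $\mathbb Z$ of relative dimension $n$, and let $\hat L\in\widehat{CH}{}^1(X)_{\mathbb R}$ be the class of a Hermitian line bundle. For $2p\le n+1$ put $m=n+1-2p$. The *arithmetic standard conjectures* for $(X,\hat L)$ are the following assertions.

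- **(HL)** The map $\hat L^m:\widehat{CH}{}^p(X)_{\mathbb R}\to\widehat{CH}{}^{n+1-p}(X)_{\mathbb R}$ is bijective.
- **(HI)** If $0\ne x\in\widehat{CH}{}^p(X)_{\mathbb R}$ and $\hat L^{m+1}x=0$, then $(-1)^p\deg(x^2\hat L^m)>0$.

They are expected whenever $\hat L$ is arithmetically ample [So].

In codimension one, (HI) is due to Faltings [Fa] and Hriljac [Hr] for surfaces and to Moriwaki [Mor] in general. Much less is known in higher codimension. Künnemann [Kü] treated projective space. For cellular varieties, Künnemann and Maillot [KM] proved both assertions after multiplying the norm by a sufficiently small, unspecified constant; see [Ta, Zh] for conditional results of the same kind. A prescribed metric is more delicate. Kresch and Tamvakis [KT] settled the Grassmannians $G(2,N)$ with the Plücker metric, using the arithmetic Schubert calculus and estimates for Racah polynomials. The general Grassmannian was left open there.

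In this paper, we prove (HL) and (HI) for the moduli spaces of stable representations of an arbitrary acyclic quiver, with an arbitrary coprime dimension vector (Theorem 6.1). Besides positive curvature, we only ask that the metric be induced by Hermitian structures on the universal representation for which all arrows have norm at most one, and less than one at some point. No rescaling is involved. This covers all Grassmannians with the Plücker metric and, more generally, Kronecker moduli (Corollary 6.2). Configuration spaces of points with their Kempf–Ness metric are treated in Corollary 6.3. The proof uses neither a presentation of the arithmetic Chow ring nor a group action on the moduli space. We do not prove the conjectures for *every* arithmetically ample metric on these spaces.

Our approach is variational. We attach to $\hat L$ a number $\lambda(\hat L)$ whose positivity implies (HL) and (HI); closely related criteria appear in [KT, Theorem 1] and [Zh, Appendix A]. A Hessian calculation shows that $\lambda$ is concave (Theorem 3.1). Quiver moduli are Kähler quotients [Ki], and their Kempf–Ness metrics [KN, Bu, Ma] depend concavely on the level of the momentum map. We move this level along a line until the quotient becomes empty in both directions. Concavity survives the walls on the way, and the two ends are controlled by smaller moduli spaces.

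Several ingredients have geometric precedents. Convexity of the Hodge–Riemann locus of a finite-dimensional Lefschetz module is established by Li and Zheng [LZ]. Following the Hodge–Riemann relations through flips goes back to McMullen [Mc], and the limits in Section 4 are modeled on de Cataldo and Migliorini [dCM]. The geometry of a wall is that of [GuS, Th, DH], and auxiliary flags are used to simplify walls as in Mochizuki [Moc].

**Organization of the paper.** In Section 2, we introduce the slope operator and its smallest eigenvalue $\lambda$. In Section 3, we prove that $\lambda$ is concave and monotone. In Section 4, we calculate it for pull-backs to flag bundles and blow-ups. We apply these results to flagged representations in Section 5, and to quiver moduli and Grassmannians in Section 6. The appendix collects our conventions and the facts we use from arithmetic intersection theory.

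## 2 The slope operator of a Hermitian line bundle

### 2.1 Tate varieties

A *variety* is a smooth projective $\mathbb Z$-scheme with geometrically connected fibers. We call a variety $X$ *Tate* if $CH(X)_{\mathbb R}\otimes CH(T)_{\mathbb R}\to CH(X\times T)_{\mathbb R}$ is surjective for every variety $T$. By the projective bundle and blow-up formulas [Fu, §§3.3, 6.7, 20.2], this class is closed under products, flag bundles, and blow-ups along Tate subvarieties. It is also closed under images by surjective morphisms of varieties.

Write $H^p=H^{2p}(X(\mathbb C),\mathbb R)$ and $H=\bigoplus H^p$.

**Lemma 2.1.** *If $X$ is Tate, then $X(\mathbb C)$ has no odd cohomology and the sequence*
$$0\to\tilde A^{p-1,p-1}(X)\xrightarrow{\ a\ }\widehat{CH}{}^p(X)\to H^p\to0$$
*is exact.*

*Proof.* Write the class of the diagonal as $\sum y_i\times z_i$. Then every cohomology class is a combination of the $z_i$. Since $CH(\operatorname{Spec}\mathbb Z)_{\mathbb R}=\mathbb R$, every $x\in CH(X)_{\mathbb R}$ equals $\sum(\int_{X(\mathbb C)}xy_i)z_i$. Hence $CH^p(X)_{\mathbb R}=H^p$.

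If $a(\eta)=0$, then $dd^c\eta=0$, and by (A.1) the form $\eta$ pairs to zero with all of $H$. So $\eta\in\operatorname{im}\partial+\operatorname{im}\bar\partial$. ∎

### 2.2 The slope operator and the standard conjectures

Let $X$ be Tate of relative dimension $n$. Let $\hat L\in\widehat{CH}{}^1(X)$ be *positive*, that is, $\omega=\omega(\hat L)$ is a Kähler form. Denote by $L$ its cohomology class. For $2p\le n$, let $P^p\subset H^p$ be the primitive subspace, with its positive definite form
$$Q(\alpha,\beta)=(-1)^p\int\alpha\beta L^{n-2p}.$$

Let $\sigma:H\to\widehat{CH}(X)$ be a graded linear section. Then
$$\hat L\,\sigma x-\sigma(Lx)=a(\eta_x),$$
and the harmonic part of $\eta_x$ defines an endomorphism $T_\sigma$ of $H$ of degree zero. Harmonic projection commutes with multiplication by $\omega$. So changing $\sigma$ changes $T_\sigma$ by a commutator $[L,U]$, where $U$ has degree $-1$. The Lefschetz $\mathfrak{sl}_2$ acts on $\operatorname{End}H$, and the endomorphisms of degree zero are the direct sum of the invariants and these commutators.

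**Definition 2.2.** The *slope operator* $S$ of $\hat L$ is the $\mathfrak{sl}_2$-invariant component of $T_\sigma$. It does not depend on $\sigma$.

By the $dd^c$-lemma, we may choose $\sigma$ so that all forms $\omega(\sigma x)$ are harmonic. Then $\eta_x$ may be taken harmonic. After adding $a\circ U$ to $\sigma$ for a suitable $U$, we have
$$\hat L\,\sigma x=\sigma(Lx)+a(Sx).\tag{2.1}$$
We call such a section *adapted*. For $\alpha,\beta\in P^p$ and $m=n+1-2p$, it satisfies
$$\hat L^m\sigma\alpha=m\,a(L^{m-1}S\alpha),\qquad(-1)^p\deg(\sigma\alpha\cdot\sigma\beta\cdot\hat L^m)=m\,Q(S\alpha,\beta).\tag{2.2}$$
So $S$ is symmetric on each $P^p$, and hence self-adjoint for the Poincaré pairing.

The *minimal slope* $\lambda(X,\hat L)$, or simply $\lambda(\hat L)$, is the smallest eigenvalue of $S$. It is continuous in smooth families. Directly from (2.1), for $s>0$ and $c\in\mathbb R$,
$$\lambda(s\hat L+a(c))=s\lambda(\hat L)+c,\qquad\lambda(X\times X',\hat L\boxplus\hat L')=\lambda(\hat L)+\lambda(\hat L').\tag{2.3}$$

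**Proposition 2.3.** *If $\lambda(\hat L)\ge0$, then $(-1)^p\deg(x^2\hat L^m)\ge0$ for all $x\in\widehat{CH}{}^p(X)$ with $m=n+1-2p\ge0$ and $\hat L^{m+1}x=0$. If $\lambda(\hat L)>0$, then (HL) and (HI) hold.*

*Proof.* Let $\sigma$ be adapted, and let $\mathcal D$ be the space of classes $a(\eta)$ where $\eta$ has zero harmonic part. The decomposition
$$\widehat{CH}(X)=\bigl(\sigma H\oplus aH\bigr)\oplus\mathcal D$$
into two summands is orthogonal and stable under $\hat L$. On $\mathcal D$, both (HL) and (HI) always hold; see (A.3). So let $x=\sigma u+a(v)$ with $u\in H^p$ and $v\in H^{p-1}$. By (2.1),
$$\hat L^kx=\sigma(L^ku)+a(kL^{k-1}Su+L^kv).$$

Suppose that $\hat L^{m+1}x=0$. Then $u=\alpha+L\beta$ with $\alpha,\beta$ primitive (and $\alpha=0$ if $m=0$), and $v=-(m+1)S\beta$. Since $S$ is self-adjoint, (2.1) gives $\deg(\sigma(Ly)\,\sigma z)=\deg(\sigma y\,\sigma(Lz))$. Therefore
$$\deg(\sigma u\,\sigma(L^mu))=\deg(\sigma u\,\sigma(L^{m+1}\beta))=\deg(\sigma(L^{m+1}u)\,\sigma\beta)=0.$$
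The remaining terms give
$$(-1)^p\deg(x^2\hat L^m)=m\,Q(S\alpha,\alpha)+(m+2)\,Q(S\beta,\beta).$$
This proves the first claim, and (HI) when $\lambda>0$. In that case $\hat L^m$ is injective on $\sigma H^p\oplus aH^{p-1}$, and (HL) follows by comparing dimensions. ∎

## 3 Concavity of the minimal slope

Throughout this section, $X$ is a Tate variety of relative dimension $n$.

**Theorem 3.1.** *The function $\lambda$ is concave on the cone of positive classes. Moreover, let $\alpha\in P^p$ be an eigenvector of $S$ for the eigenvalue $\lambda(\hat L)$ with $Q(\alpha,\alpha)=1$. Put $x=\sigma\alpha$ for an adapted section $\sigma$, and $\hat L_0=\hat L-a(\lambda(\hat L))$. Then, whenever $\hat L+\hat e$ is positive,*
$$\lambda(\hat L+\hat e)\le\lambda(\hat L)+(-1)^p\deg(x^2\hat L_0^{\,n-2p}\hat e).\tag{3.1}$$

*Proof.* By (2.3), we may assume $\lambda(\hat L)=0$. Let $\hat L_t=\hat L+t\hat e$. Choose adapted sections $\sigma_t$ depending smoothly on $t$, and let $S_t$ be the slope operators. Let $\alpha_t$ be a smooth family of $L_t$-primitive unit vectors of degree $p$ with $S_0\alpha_0=0$. Put $m=n+1-2p$ and $x_t=\sigma_t\alpha_t$. By (2.2),
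$$\hat L_t^mx_t=m\,a(L_t^{m-1}S_t\alpha_t),\qquad f(t):=(-1)^p\deg(x_t^2\hat L_t^m)\ge m\lambda(\hat L_t).\tag{3.2}$$
Write $x=x_0$. Since $\hat L^mx=0$, we have $f(0)=0$ and $f'(0)=m(-1)^p\deg(x^2\hat L^{m-1}\hat e)$. Thus (3.1) will follow from concavity.

To prove concavity, we choose $\alpha_t$ more carefully. Identify the primitive spaces of degree $p$ isometrically. Let $\alpha_0$ be an eigenvector of the compression of $\dot S_0$ to $\ker S_0$. Adding a constant $a(c)$ to $\hat e$ changes $\lambda(\hat L_t)$ by a linear function, so we may assume that the eigenvalue is zero. Then we can choose $\dot\alpha_0\perp\ker S_0$ with $S_0\dot\alpha_0+\dot S_0\alpha_0=0$. In particular, $f'(0)=0$.

Let $y=\dot x_0$. Differentiating the first identity in (3.2) gives
$$\hat L^{m-1}z=0\quad\text{for }z=m\,\hat e\,x+\hat Ly,\qquad\text{and hence}\qquad\hat L^{m+1}y=0.\tag{3.3}$$
The terms of $f''(0)$ containing $\ddot x_0$ vanish, because $\hat L^mx=0$. Thus
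$$\tfrac12f''(0)=(-1)^p\deg\Bigl(y^2\hat L^m+2m\,xy\,\hat e\hat L^{m-1}+\tbinom m2x^2\hat e^2\hat L^{m-2}\Bigr).$$
By (3.3), we have $m\,xy\,\hat e\hat L^{m-1}=-y^2\hat L^m$ and, if $m\ge2$, also $m^2x^2\hat e^2\hat L^{m-2}=z^2\hat L^{m-2}+y^2\hat L^m$. We obtain
$$f''(0)=-\frac{m+1}m(-1)^p\deg(y^2\hat L^m)-\frac{m-1}m(-1)^{p+1}\deg(z^2\hat L^{m-2}),$$
where the last term is absent for $m=1$. In view of (3.3), Proposition 2.3 applies to $y$ in codimension $p$ and to $z$ in codimension $p+1$. So $f''(0)\le0$.

We have shown that, on every line and at every point, the continuous function $\lambda$ is bounded above by an affine function that agrees with it at that point, up to an error $o(t^2)$. Such a function is concave. ∎

**Corollary 3.2.** *Let $\hat L$ and $\hat L'$ be positive.*

*(i) If $\hat L-\hat L'=a(\psi)$ with $\psi\ge0$, then $\lambda(\hat L')\le\lambda(\hat L)$. The inequality is strict unless $\psi=0$.*

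*(ii) Let $D\subset X$ be a Tate divisor, with $\hat D$ and $g$ as in (A.2). Suppose that $\hat L-\hat L'=c\hat D+a(\psi)$, where $c\ge0$ and $cg+\psi\ge0$ off $D$. If $\lambda(D,\hat L|_D)\ge\lambda(X,\hat L)$, then $\lambda(\hat L')\le\lambda(\hat L)$.*

*Proof.* Apply (3.1) with $\hat e=\hat L'-\hat L$. The form $\omega(x)$ is harmonic and primitive. So $\mu=(-1)^p\omega(x)^2\omega^{n-2p}$ is a nonnegative volume form, and by unique continuation it vanishes on no open set. In case (i), $\lambda(\hat L)-\lambda(\hat L')\ge\int\psi\,\mu$. In case (ii), (A.2) gives
$$\lambda(\hat L)-\lambda(\hat L')\ge c\,(-1)^p\deg\bigl(x^2\hat L_0^{\,n-2p}|_D\bigr)+\int(cg+\psi)\,\mu .$$
We have $\hat L_0^{\,n+1-2p}x=0$ and $\lambda(D,\hat L_0|_D)\ge0$. So the first term is nonnegative by Proposition 2.3, applied on $D$. ∎

If $\hat N$ has only semipositive curvature, we set
$$\lambda(\hat N)=\lim_{\varepsilon\downarrow0}\lambda(\hat N+\varepsilon\hat A)\in[-\infty,\infty),$$
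where $\hat A$ is positive. The limit exists by concavity. It does not depend on $\hat A$, because $\lambda$ is superadditive and, for any positive $\hat A'$, the class $K\hat A-\hat A'$ is positive for large $K$. The extended function is again concave and homogeneous.

## 4 The minimal slope of a pull-back

Both results of this section rest on the following observation.

**Lemma 4.1.** *Let $\hat L_\varepsilon$, $\varepsilon>0$, be positive classes on a Tate variety $X$. Let $V$ be a graded vector space with a nondegenerate pairing, an operator $L_V$ satisfying hard Lefschetz, and an operator $S_V$ of degree zero commuting with $L_V$. Let $\sigma_\varepsilon:V\to\widehat{CH}(X)$ be graded linear maps inducing isomorphisms $V\cong H$. Assume that, as $\varepsilon\to0$, the Poincaré pairing converges to the pairing of $V$, and that*
$$\hat L_\varepsilon\,\sigma_\varepsilon v=\sigma_\varepsilon(L_Vv+o(1))+a\bigl(\omega(\sigma_\varepsilon S_Vv)\bigr)+a(\eta_{\varepsilon,v}),\tag{4.1}$$
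*where the harmonic part of $\eta_{\varepsilon,v}$ tends to zero in $L^2(\omega(\hat L_\varepsilon))$. Then $\lambda(\hat L_\varepsilon)$ tends to the smallest eigenvalue of $S_V$.*

*Proof.* The Lefschetz operators converge to $L_V$, and hence so do their $\mathfrak{sl}_2$-triples. The $L^2$-product of harmonic forms is expressed through the Lefschetz decomposition and the Poincaré pairing. It therefore converges to a nondegenerate, hence positive definite, form on $V$. So (4.1) gives $T_{\sigma_\varepsilon}\to S_V$. Since $S_V$ is invariant under the limiting triple, the slope operators converge to $S_V$ as well. ∎

We call a class $a(\eta_\varepsilon)$ *negligible* if the harmonic part of $\eta_\varepsilon$ tends to zero in this sense.

**Proposition 4.2.** *Let $Y$ be Tate, let $\hat L$ be positive on $Y$, and let $\pi:X\to Y$ be a fiber product of (partial) flag bundles. Then $\lambda(X,\pi^*\hat L)=\lambda(Y,\hat L)$.*

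*Proof.* Let $F$ be a complex fiber, of dimension $r$. Let $\hat A$ be positive on $X$, and put $\hat L_\varepsilon=\pi^*\hat L+\varepsilon\hat A$. Choose classes $\hat e_b\in\widehat{CH}{}^{k_b}(X)$ restricting to a basis $e_b$ of $H(F)$, and an adapted section $\sigma$ on $Y$. On $V=H(Y)\otimes H(F)$, put $L_V=L\otimes1+1\otimes A|_F$ and $S_V=S\otimes1$. Define
$$\sigma_\varepsilon(y\otimes e_b)=\varepsilon^{k_b-r/2}\,\pi^*(\sigma y)\,\hat e_b .$$
The Poincaré pairing converges to the product pairing, because fiber integration kills classes of degree less than $r$.

By the Leray–Hirsch theorem and Lemma 2.1, the class $\hat A\hat e_b$ is the sum of three terms:

1. the combination of the $\hat e_{b'}$ that expresses $A|_F\cdot e_b$;
2. a sum of classes $\pi^*(\hat y')\,\hat e_{b'}$ with $k_{b'}\le k_b$;
3. a class $a(\eta_b)$, where $\eta_b$ has type $(k_b,k_b)$.

Multiply by $\varepsilon^{k_b+1-r/2}\pi^*\sigma y$, and write each product $\sigma y\cdot\hat y'$ in the form $\sigma y''+a(\xi)$. This yields (4.1). The form $\eta_{\varepsilon,v}$ is $\varepsilon^{k_b+1-r/2}$ times a fixed sum of products of a pulled-back form and a form of degree at most $2k_b$.

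For the metric $\omega(\hat L_\varepsilon)$, such a product has pointwise norm $O(\varepsilon^{-k_b})$, and the total volume is $O(\varepsilon^r)$. Hence $\|\eta_{\varepsilon,v}\|_{L^2}=O(\varepsilon)$, and Lemma 4.1 applies. ∎

**Proposition 4.3.** *Let $Z\subset Y$ be Tate varieties, where $Z$ has codimension $c\ge2$, and assume that $H(Y)\to H(Z)$ is surjective. Let $\pi:W\to Y$ be the blow-up along $Z$, and let $\hat L$ be positive on $Y$. Then*
$$\lambda(W,\pi^*\hat L)=\min\{\lambda(Y,\hat L),\lambda(Z,\hat L|_Z)\}.$$

*Proof.* We omit $\pi^*$ from the notation. Let $E$ be the exceptional divisor. Choose a metric on $\mathcal O(E)$ such that $K\hat L-\hat E$ is positive for large $K$. We have to find the limit of $\lambda(\hat L_\varepsilon)$ for $\hat L_\varepsilon=\hat L-\varepsilon\hat E$.

*Estimates.* Let $\varrho=\|1_E\|^2$. Near $E$, use coordinates $(z,w,u_2,\dots,u_c)$ in which $\pi=(z,w,wu_2,\dots,wu_c)$. The metric $\omega(\hat L_\varepsilon)$ is uniformly equivalent to
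$$|dz|^2+|dw|^2+(\varrho+\varepsilon)|du|^2.$$
This has the following consequences.

- Pulled-back forms are bounded.
- A fixed $2$-form has norm $O((\varrho+\varepsilon)^{-1})$.
- Every fixed form has norm $O((\varrho+\varepsilon)^{1-c})$. The volume density is $O((\varrho+\varepsilon)^{c-1})$, so its $L^2$-norm is $O(\varepsilon^{(1-c)/2})$.

The Green function of $\hat E$ is $g=-\frac12\log\varrho$. Let $\chi$ be a cutoff function that equals $1$ near $0$ and is supported in $[0,1)$. Put
$$g_\varepsilon=-\tfrac12\chi(\varrho/\varepsilon)\log(\varrho/\varepsilon),\qquad\hat E_\varepsilon=\hat E+a(g_\varepsilon-g).$$
Then $g_\varepsilon-g$ is smooth and $O(|\log\varepsilon|)$, and $\|g_\varepsilon\|_{L^2}=O(\varepsilon^{c/2})$.

We claim that for $k\ge1$ and fixed $\hat x\in\widehat{CH}(Y)$,
$$\hat x|_Z=0\quad\Longrightarrow\quad\varepsilon^{k-c/2}\,\hat x\,\hat E_\varepsilon\hat E^{k-1}\ \text{ is negligible.}\tag{4.2}$$
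Indeed, this class is cohomologically trivial, so it equals some $a(\eta)$. Let $\gamma$ be a harmonic form. Multiplying by a class with curvature $\gamma$ and using (A.2), we find
$$\int\eta\,\gamma=\varepsilon^{k-c/2}\int g_\varepsilon\,\omega(\hat x)\,\omega(\hat E)^{k-1}\gamma=O(\varepsilon)\|\gamma\|_{L^2}.$$

*The model.* Let $\sigma_Y$ and $\sigma_Z$ be adapted sections. By Lemma 2.1 and the hypothesis, $\widehat{CH}(Y)\to\widehat{CH}(Z)$ is surjective. Choose a graded linear map $\beta\mapsto\tilde\beta$ from $H(Z)$ to $\widehat{CH}(Y)$ with $\tilde\beta|_Z=\sigma_Z\beta$. Put
$$\sigma^0x=\sigma_Yx,\qquad\sigma^k\beta=\varepsilon^{k-c/2}\,\tilde\beta\,\hat E_\varepsilon\hat E^{k-1}\quad(1\le k\le c).$$
The maps $\sigma^0,\dots,\sigma^{c-1}$ identify $V=H(Y)\oplus H(Z)\otimes\mathbb R^{c-1}$ with $H(W)$.

We have $\pi_*E^k=0$ for $0<k<c$, and $\pi_*E^c=\pm[Z]$. So the Poincaré pairing converges to a nondegenerate pairing, which pairs $H(Y)$ with itself and the $k$-th copy of $H(Z)$ with the $(c-k)$-th. Let $J$ be the shift $k\mapsto k+1$ on $\mathbb R^{c-1}$, and put
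$$L_V=L\oplus(L\otimes1-1\otimes J),\qquad S_V=S_Y\oplus(S_Z\otimes1).$$
It remains to verify (4.1).

*The exceptional classes.* By (2.1), the class $\hat L\tilde\beta-\widetilde{L\beta}-a(\omega(\widetilde{S_Z\beta}))$ restricts to zero on $Z$. So (4.2) gives, modulo negligible classes,
$$\hat L_\varepsilon\,\sigma^k\beta\equiv\sigma^k(L\beta)-\sigma^{k+1}\beta+a\bigl(\omega(\sigma^kS_Z\beta)\bigr)\qquad(1\le k<c).$$
To handle $\sigma^c\beta$, write $\tilde\beta\hat E^c=\sigma_Yx+\sum_{k=1}^{c-1}\tilde\beta_k\hat E^k+a(\eta)$. Then, for a fixed form $\eta'$,
$$\sigma^c\beta=\varepsilon^{c/2}\sigma^0x+\sum_{k=1}^{c-1}\varepsilon^{c-k}\sigma^k\beta_k+\varepsilon^{c/2}a\bigl(\eta+(g_\varepsilon-g)\eta'\bigr).$$
The coefficients tend to zero, and the last term has $L^2$-norm $O(\varepsilon^{1/2}|\log\varepsilon|)$.

*The pulled-back classes.* Here the only error term is $\varepsilon\hat E\,\sigma_Yx$. Write $\sigma_Yx=\tilde\beta+\hat x'+a(\xi)$ with $\hat x'|_Z=0$. Then
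$$\varepsilon\hat E\,\sigma_Yx=\varepsilon^{c/2}\sigma^1\beta+\varepsilon\hat E_\varepsilon\hat x'+a\bigl(\varepsilon(g-g_\varepsilon)\,\omega(\tilde\beta+\hat x')\bigr)+a\bigl(\varepsilon\,\omega(\hat E)\,\xi\bigr).$$
The second term is negligible by (4.2), and the third is $O(\varepsilon|\log\varepsilon|)$. The form in the fourth is $O(\varepsilon/(\varrho+\varepsilon))$, which tends to zero in $L^2$ by dominated convergence. Now Lemma 4.1 applies. ∎

## 5 Application: Moduli of flagged representations

### 5.1 Stability and Kempf–Ness weights

Let $\Gamma$ be an acyclic quiver and $d$ a dimension vector. We discard the vertices with $d_i=0$, and number the others $0,1,2,\dots$ so that every arrow increases the number. A *flagged representation* is a representation $V=(V_i,v_e)$ of dimension $d$ together with a full flag $F_{i1}\subset\dots\subset F_{id_i}=V_i$ at each vertex.

Let $\mathcal I=\{(i,j):1\le j\le d_i\}$. A *parameter* is a vector $\tau\in\mathbb R^{\mathcal I}$ with $\tau_{i1}>\dots>\tau_{id_i}$ and $\sum\tau_{ij}=0$. For $I\subset\mathcal I$, write $\tau(I)=\sum_I\tau_{ij}$. We call $\tau$ *generic* if $\tau(I)\neq0$ for all proper nonempty $I$. The *type* of a subrepresentation $U$ is the set of $(i,j)$ with $U_i\cap F_{ij}\ne U_i\cap F_{i,j-1}$. We call $V$ *stable* (*semistable*) if $\tau(I)<0$ ($\le0$) whenever $I$ is the type of a proper nonzero subrepresentation.

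This is King's stability for a larger quiver. Attach to each vertex a leg $(i,1)\to\dots\to(i,d_i)=i$ with dimensions $1,\dots,d_i$. Give $(i,j)$ the parameter $\tau_{ij}-\tau_{i,j+1}$ for $j<d_i$, and $\tau_{id_i}$ for $j=d_i$. Semistability forces the maps along the legs to be injective, and it then reduces to the condition above. Only finitely many signs matter, so real parameters cause no difficulty.

For generic $\tau$, we thus obtain a fine moduli space $M_\tau$ that is smooth and projective over $\mathbb Z$ [Ki, Se, BDF]. If nonempty, it is a variety. It carries the line bundles $\mathcal L_{ij}=F_{ij}/F_{i,j-1}$, defined up to a common twist. The differences of their Chern classes generate its cohomology ring [KW]. We consider the real line bundle
$$L_\tau=\bigotimes\mathcal L_{ij}^{-\tau_{ij}}.$$

Let $V$ be a complex flagged representation, with frames $\ell_{ij}$ of the lines $\mathcal L_{ij}$. A Hermitian structure $h$ on the spaces $V_i$ induces the weight
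$$\varphi_h(\tau)=\sum\tau_{ij}\log\|\ell_{ij}\|_h$$
on $L_\tau$. We call $h$ *contractive* if every arrow has operator norm at most one, and put
$$\varphi_\infty(\tau)=\inf\{\varphi_h(\tau):h\text{ contractive}\}.$$
A weight $\varphi$ on $L_\tau$ over $M_\tau(\mathbb C)$ is *admissible* if it is smooth, has positive curvature, and satisfies $\varphi\ge\varphi_\infty(\tau)$.

**Lemma 5.1.** *Let $\mathcal T$ be a bounded set of parameters and $\delta>0$. There is a function $\varphi^\delta(\tau)$ of framed flagged representations with the following properties.*

*(i) It is concave in $\tau$.*

*(ii) For $\tau\in\mathcal T$, we have $\varphi_\infty(\tau)\le\varphi^\delta(\tau)\le\varphi_\infty(\tau)+\delta$.*

*(iii) For generic $\tau\in\mathcal T$, it is an admissible weight that depends smoothly on $\tau$.*

*Proof.* For $b>0$ and an integer $k\ge1$, put
$$\rho(v,h)=b\sum_e\operatorname{tr}\bigl(v_e^*v_e+(v_e^*v_e)^k\bigr),\qquad\varphi^\delta(\tau)=\inf_h\bigl(\varphi_h(\tau)+\rho(v,h)\bigr),$$
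where $h$ now runs through all Hermitian structures. This is an infimum of affine functions of $\tau$, which proves (i).

Choose $b$ so small that $\rho\le\delta$ for contractive $h$. This gives the upper bound in (ii). Suppose next that the largest norm of an arrow for $h$ is $e^s>1$. Multiplying the norm of $V_i$ by $e^{-is}$ makes $h$ contractive. It changes $\varphi_h(\tau)$ by at most $Cs$, where $C$ depends only on $\mathcal T$. Since $\rho\ge be^{2ks}\ge2bks$, the lower bound holds once $2bk\ge C$.

Statement (iii) is the Kempf–Ness theorem, as follows. For fixed $h$, the function $\rho$ is strictly plurisubharmonic on the space of representations, and $\varphi_h(\tau)$ has positive curvature on the product of the flag manifolds. Their sum therefore defines an invariant Kähler form. As a function of $h$, this sum is geodesically convex and its derivative is the momentum map.

Let $V$ be stable, and consider a geodesic ray of Hermitian structures that is not a common rescaling. It determines a filtration of $V$. If this filtration is not by subrepresentations, then $\rho$ grows exponentially. Otherwise, $\varphi_h(\tau)$ has positive asymptotic slope by stability. So the infimum is attained. As $V$ has only scalar automorphisms, the minimum is unique and nondegenerate modulo common rescalings. Hence $\varphi^\delta(\tau)$ is smooth in $(V,\tau)$, and its curvature is the reduced Kähler form. ∎

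### 5.2 Crossing a wall

Let $\tau_t=\tau_0+t\theta$. Assume that $\tau_0$ vanishes on exactly one pair $\{I,I^c\}$ of proper nonempty subsets, and that $\theta(I)<0$. Let $M_\pm$ be the moduli spaces for small $\pm t>0$. The restrictions $\tau',\tau''$ of $\tau_0$ to $I$ and $I^c$ are generic parameters for smaller dimension vectors. Put $B=M_{\tau'}\times M_{\tau''}$.

For $(V',V'')\in B$, the nonsplit extensions $0\to V'\to V\to V''\to0$ in which $V'$ has type $I$ sweep out a locus $Z_+\subset M_+$. The extensions in the opposite order sweep out $Z_-\subset M_-$. The next lemma is the standard description of a flip [Th]. We include the argument because we need it over $\mathbb Z$.

**Lemma 5.2.** *If $B$ is empty, then $M_+=M_-$. In general, the following holds.*

*(i) If $M_\pm$ and $B$ are nonempty, then $Z_\pm$ is a projective bundle over $B$, and $H(M_\pm)\to H(Z_\pm)$ is surjective.*

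*(ii) If $M_\mp$ is empty, then $M_\pm=Z_\pm$.*

*(iii) If $M_+$, $M_-$ and $B$ are nonempty, then the blow-ups $\pi_\pm:W\to M_\pm$ along $Z_\pm$ coincide. The exceptional divisor is $E=Z_+\times_BZ_-$, and $W$ embeds in $M_+\times M_-$.*

*Proof.* Let $R$ be the $\tau_0$-semistable locus in the representation space of the quiver with legs. Let $G$ be the base change group modulo scalars, and let $M_0$ be the GIT quotient. A point of $R$ that is not stable is an extension of some $V'$ and $V''$ in one of the two orders. Its stabilizer is trivial unless the extension splits, in which case it is $\mathbb G_m$. In particular, $M_+\setminus Z_+=M_-\setminus Z_-$ is the $\tau_0$-stable locus. This proves the first claim and (ii).

Choose $\iota\in I$ and $\iota'\notin I$. The character of $G$ defining $\mathcal L_\iota\otimes\mathcal L_{\iota'}^{-1}$ restricts to an isomorphism on each nontrivial stabilizer. Its kernel $G'$ is therefore reductive and acts freely on $R$. So $N=R/G'$ is smooth over $\mathbb Z$ and affine over $M_0$ [Se, Al].

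The group $G/G'=\mathbb G_m$ acts on $N$ with fixed locus $B$, and freely elsewhere. The normal bundle of $B$ is $\operatorname{Ext}^1(V'',V')\oplus\operatorname{Ext}^1(V',V'')$, with weights $\pm1$. Hence the attracting and repelling loci are vector bundles over $B$ [He], and $Z_\pm$ are their projectivizations. The relative hyperplane class is $\pm c_1(\mathcal L_\iota\otimes\mathcal L_{\iota'}^{-1})$. The generators of $H(B)$ also come from the $\mathcal L_{ij}$. This proves (i).

Over an affine open subset $\operatorname{Spec}A_0$ of $M_0$, write $N=\operatorname{Spec}A$ with $A=\bigoplus_{k\in\mathbb Z}A_k$. The ideal generated by $A_{>0}$ is generated by $A_1$. Indeed, this can be checked along closed orbits. At a fixed point it follows from the normal weights, and on a free closed orbit some element of $A_1$ is invertible. The same holds for negative degrees.

With a suitable sign convention for the grading, $M_+$ is thus covered by the spectra of the rings $A_0[A_1/x]$ for $x\in A_1$. On such a chart, the ideal of $Z_+$ is generated by $xA_{-1}$. So the blow-up is covered by the spectra of
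$$A_0[A_1/x,\ A_{-1}/y],\qquad x\in A_1,\ y\in A_{-1},$$
with exceptional divisor $xy=0$. This description is symmetric in the two signs. Moreover, each of these rings is generated by a chart of $M_+$ and a chart of $M_-$. This proves (iii). ∎

### 5.3 Nonnegativity of the minimal slope

We first record how to remove auxiliary flags. The notions of contractive structure and admissible weight make sense verbatim for representations without flags.

**Lemma 5.3.** *Let $(M,L)$ be a nonempty moduli space of flagged or ordinary representations, with its line bundle. Let $\pi:\tilde M\to M$ be a fiber product of flag bundles of universal bundles. Suppose that $\tilde M=M_{\tau_\varepsilon}$ and $L_{\tau_\varepsilon}=\pi^*L\otimes A^\varepsilon$ for small $\varepsilon>0$, where $A$ is relatively ample and built from the new flags. Suppose also that each contractive $h$ at a point of $M$ induces a contractive structure at the points above it, with weight $\varphi_h+\varepsilon\varphi^A_h$. Here $\varphi_h^A$ is the weight that $h$ induces on $A$.*

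*If $\tilde M$ is Tate and $\lambda\ge0$ for all admissible weights on the $L_{\tau_\varepsilon}$, then the same holds for $(M,L)$.*

*Proof.* As an image of $\tilde M$, the variety $M$ is Tate. Let $\varphi$ be admissible on $L$, let $\delta>0$, and fix a weight $\varphi^A$ on $A$ with positive curvature along the fibers.

At each point of $M(\mathbb C)$, there is an $h$ with $\varphi_h<\varphi+\delta/2$ for which all arrows have norm less than one. Both properties persist for an extension of $h$ to a neighborhood. By compactness, $\pi^*\varphi+\delta+\varepsilon\varphi^A$ is admissible for small $\varepsilon$. Letting $\varepsilon\to0$, Proposition 4.2 gives $\lambda(M,\varphi)+\delta\ge0$. ∎

**Theorem 5.4.** *Let $\tau$ be generic and $M_\tau$ nonempty. Then $M_\tau$ is Tate, and $\lambda(M_\tau,\varphi)\ge0$ for every admissible weight $\varphi$ on $L_\tau$.*

*Proof.* Let $\nu$ be the largest number of arrows between two vertices. We argue by lexicographic induction on $(\nu,\sum d_i)$.

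**Case 1: at most two vertices and at most one arrow.** The quiver with legs is a union of quivers of type $A$. A stable representation is indecomposable, so all $d_i=1$ and $M_\tau=\operatorname{Spec}\mathbb Z$. The minimal slope is the value of $\varphi$ on integral frames. With one vertex, $\tau=0$ and $\varphi_\infty=0$. With two vertices, $\tau=(s,-s)$ for some $s>0$, and the arrow maps an integral frame to an integral frame. So $\varphi_h\ge0$ for every contractive $h$.

**Case 2: two vertices and $\nu\ge2$ arrows $0\to1$.** Replace one arrow by a path $0\to*\to1$, with $d_*=d_0$. This lowers $\nu$. Let $u:V_0\to V_*$ be the first arrow of the path. Fix numbers $\kappa_1>\dots>\kappa_{d_0}$ with sum zero. Give the three vertices the parameters
$$\tau_{0j}+K,\qquad-K+\varepsilon\kappa_j,\qquad\tau_{1j}.$$
For $K$ large and $\varepsilon$ small, this parameter $\tau_\varepsilon$ is generic.

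If $u$ is not invertible, then $(V_0,\operatorname{im}u,V_1)$ is destabilizing. If $u$ is invertible, then subrepresentations with $U_*\ne u(U_0)$ have negative weight. The remaining ones correspond to the subrepresentations of the composed representation of $\Gamma$, with the same weight up to $O(\varepsilon)$. So $M_{\tau_\varepsilon}$ is the full flag bundle of $V_0$ over $M_\tau$. A contractive structure lifts by making $u$ an isometry. The claim follows from the induction hypothesis and Lemma 5.3.

**Case 3: at least three vertices.** Choose numbers $\theta_i$ with $\sum d_i\theta_i=0$ that are positive at the first and at the last vertex. Consider the line
$$(\tau_t)_{ij}=\tau_{ij}+t\theta_i.$$
For $t\gg0$, the subrepresentation supported at the last vertex destabilizes. For $t\ll0$, the one supported away from the first vertex does. So $M_t:=M_{\tau_t}$ is empty for large $|t|$, locally uniformly in $\tau$.

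Fix $\delta>0$. Take $\varphi^\delta$ from Lemma 5.1, for a bounded set containing the relevant parts of all nearby lines. Since $\varphi\ge\varphi^\delta(\tau)-\delta$, Corollary 3.2(i) reduces the theorem to showing that $M_\tau$ is Tate and that
$$\lambda(M_\tau,\varphi^\delta(\tau))\ge-\delta.\tag{5.1}$$
By continuity, we may perturb $\tau$. Distinct pairs $\{I,I^c\}$ define distinct hyperplanes, so we may assume that the line meets them one at a time. Then Lemma 5.2 applies at every wall.

Let $\mathcal J$ be the largest open interval around $0$ on which $M_t$ is nonempty away from the walls. It is bounded. All spaces $B$ at the walls satisfy the induction hypothesis. Near an end of $\mathcal J$, the space $M_t$ is a projective bundle over such a $B$, and hence is Tate. Crossing the walls in turn with Lemma 5.2(iii), we see that all $M_t$, $Z_\pm$, $W$ and $E$ are Tate.

For $t\in\mathcal J$ off the walls, let $\hat L_t$ be the class of $(L_{\tau_t},\varphi^\delta(\tau_t))$, and put
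$$f(t)=\min\{\lambda(M_t,\hat L_t),-\delta\}.$$
We will show that $f$ extends to a concave function on $\mathcal J$ that equals $-\delta$ near both ends. This implies (5.1).

*Step 1: between walls.* As long as $M_t$ does not change, $f$ is concave by Lemma 5.1(i), Corollary 3.2(i) and Theorem 3.1. This includes the walls at which $B$ is empty.

*Step 2: the flipping loci.* Consider a wall with $B$ nonempty, and shift $t$ so that it lies at $t=0$. We claim that
$$\lambda(Z_\pm,\hat L_t|_{Z_\pm})\ge-\delta\qquad\text{for all small }\pm t>0.\tag{5.2}$$
By symmetry, it suffices to treat $Z_+$.

Let $V\in Z_+(\mathbb C)$ be an extension of $V''$ by $V'$. Its lines $\mathcal L_{ij}$ are those of $V'$ and $V''$. A contractive $h$ on $V$ induces contractive structures $h'$ on $V'$ and $h''$ on $V''$. Summation by parts gives
$$\varphi_h(\tau_0)=\sum_i\Bigl(\sum_{j<d_i}\bigl((\tau_0)_{ij}-(\tau_0)_{i,j+1}\bigr)\log\|\det F_{ij}\|_h+(\tau_0)_{id_i}\log\|\det V_i\|_h\Bigr),$$
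where the determinants carry the induced frames. The map $F_{ij}/(F_{ij}\cap V_i')\to V_i''$ does not increase norms, and it is an isometry for $j=d_i$. Hence $\varphi_h(\tau_0)\ge\varphi_{h'}(\tau')+\varphi_{h''}(\tau'')$.

By Lemma 5.1, there are therefore admissible weights $\varphi'$ on $L_{\tau'}$ and $\varphi''$ on $L_{\tau''}$ such that, on $Z_+$,
$$\varphi^\delta(\tau_0)\ge\varphi_\infty(\tau')+\varphi_\infty(\tau'')\ge\varphi'+\varphi''-\delta/2 .$$
Fix $t_1>0$ in the adjacent chamber, and let $t=st_1$ with $0<s<1$. Concavity in $\tau$ gives, on $Z_+$,
$$\varphi^\delta(\tau_t)\ge(1-s)(\varphi'+\varphi''-\delta/2)+s\,\varphi^\delta(\tau_{t_1}).$$
The weight $\varphi'+\varphi''$ has nonnegative minimal slope on $B$, by induction and (2.3). The same holds for its pull-back to $Z_+$, by Proposition 4.2. Corollary 3.2(i) and concavity of $\lambda$ now yield
$$\lambda(Z_+,\hat L_t)\ge-(1-s)\delta/2+s\,\lambda(Z_+,\hat L_{t_1}).$$
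This proves (5.2). By Lemma 5.2(ii), it follows that $f=-\delta$ near both ends of $\mathcal J$.

*Step 3: across an interior wall.* Keep the notation of Step 2. Let $t_-<0<t_+$ be so small that (5.2) holds between them. Let $t=(1-s)t_-+st_+\ne0$, where $0<s<1$. We claim that
$$f(t)\ge f_0:=(1-s)f(t_-)+sf(t_+).\tag{5.3}$$
On $W$, consider the classes
$$\hat N=(1-s)\,\pi_-^*\hat L_{t_-}+s\,\pi_+^*\hat L_{t_+},\qquad\hat P=\pi_{\operatorname{sign}t}^*\hat L_t .$$
The class $\hat N$ is positive, because $W$ embeds in $M_+\times M_-$. Proposition 4.3 and (5.2) give
$$\lambda(W,\pi_\pm^*\hat L_{t_\pm})\ge f(t_\pm),\qquad\lambda(W,\hat P)\le\lambda(M_t,\hat L_t).$$
When the center is a divisor, the blow-up is an isomorphism and the corresponding inequality is trivial. By concavity, $\lambda(\hat N)\ge f_0$.

The line bundles underlying $\hat P$ and $\hat N$ are canonically isomorphic off $E$. Hence $\hat P-\hat N=c\hat E+a(\psi)$, where, off $E$,
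$$cg+\psi=\varphi^\delta(\tau_t)-(1-s)\varphi^\delta(\tau_{t_-})-s\,\varphi^\delta(\tau_{t_+})\ge0.$$
Since $g\to+\infty$ along $E$, we also have $c\ge0$.

For $0\le r<1$, let $\hat P_r=(1-r)\hat N+r\hat P$. Its restriction to $E$ is a convex combination of three classes pulled back along the projective bundles $E\to Z_\pm$. So $\lambda(E,\hat P_r|_E)\ge-\delta$, by (5.2), Proposition 4.2 and concavity. There are now two possibilities.

- If $\lambda(\hat P_r)\ge-\delta$, then $\lambda(\hat P_r)\ge f_0$, because $f_0\le-\delta$.
- If $\lambda(\hat P_r)<-\delta$, then Corollary 3.2(ii) applies and gives $\lambda(\hat P_r)\ge\lambda(\hat N)\ge f_0$.

Letting $r\to1$, we obtain $\lambda(M_t,\hat L_t)\ge\lambda(W,\hat P)\ge f_0$. This proves (5.3).

By Steps 1 and 3, $f$ satisfies the concavity inequality for all triples in a punctured neighborhood of each wall. So it extends to a locally concave, hence concave, function on $\mathcal J$. This finishes the proof. ∎

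## 6 Application: Quiver moduli and Grassmannians

Let $\Gamma$ be an acyclic quiver with dimension vector $d$, numbered as in Section 5.1. Let $\theta=(\theta_i)$ be integers with $\theta(d):=\sum\theta_id_i=0$. We assume that $d$ is *$\theta$-coprime*, that is, $\theta(d')\ne0$ for every dimension vector $d'\le d$ other than $0$ and $d$. A representation is stable if $\theta(\dim U)<0$ for all its proper nonzero subrepresentations $U$.

The moduli space $M$ of stable representations is smooth and projective over $\mathbb Z$. It carries a universal representation $(\mathcal V_i,v_e)$ and the ample line bundle $L_\theta=\bigotimes_i(\det\mathcal V_i)^{-\theta_i}$ [Ki, BDF].

**Theorem 6.1.** *Assume that $M$ has relative dimension $n\ge1$.*

*(i) Let $\hat L$ be the class of $L_\theta$ with an admissible weight. Then $\lambda(M,\hat L)\ge0$. In particular, (HL) and (HI) hold for $\hat L+a(c)$ for every $c>0$.*

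*(ii) Equip the bundles $\mathcal V_i$ with smooth Hermitian metrics such that all arrows have operator norm at most $1$ everywhere, and less than $1$ at one point of $M(\mathbb C)$. Assume that the induced metric on $L_\theta$ has positive curvature, and let $\hat L$ be its class. Then (HL) and (HI) hold for $(M,\hat L)$ in every codimension.*

*Proof.* (i) Fix numbers $\kappa_{i1}>\dots>\kappa_{id_i}$ with sum zero at each vertex. For small $\varepsilon>0$, the parameter $\tau_{ij}=\theta_i+\varepsilon\kappa_{ij}$ is generic. A flagged representation is $\tau$-stable if and only if its underlying representation is $\theta$-stable. So $M_\tau$ is the fiber product of the flag bundles of the $\mathcal V_i$. Now apply Theorem 5.4, Lemma 5.3 and Proposition 2.3.

(ii) Let $\psi\ge0$ be a nonzero smooth function, invariant under conjugation and supported where all arrows have norm less than one. Multiply the norm of $\mathcal V_i$ by $e^{is\psi}$. For small $s>0$, the arrows remain contractions and the curvature remains positive. So the new weight on $L_\theta$ is admissible.

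It differs from the old weight by $s\psi\sum_ii\,\theta_id_i$. The spaces $V_i$ with $i\ge k$ form a subrepresentation, so stability gives
$$\sum_ii\,\theta_id_i=\sum_{k\ge1}\sum_{i\ge k}\theta_id_i<0.$$
Hence $\lambda(\hat L)>0$, by part (i) and the strict inequality in Corollary 3.2(i). Proposition 2.3 completes the proof. ∎

Consider now the Kronecker quiver with $N$ arrows $v_e:\mathcal V_0\to\mathcal V_1$. Let $d=(r,s)$ with $\gcd(r,s)=1$, and let $\theta=(s,-r)$. By King's theorem [Ki], each stable representation has a Hermitian structure, unique up to a common factor, that solves the momentum map equations
$$\sum_ev_ev_e^*=1,\qquad\sum_ev_e^*v_e=\frac sr .\tag{6.1}$$
The function $\sum\operatorname{tr}v_e^*v_e$ is constant on solutions. So the curvature of the induced metric on $L_\theta$ is a positive multiple of the Kähler quotient form.

**Corollary 6.2.** *Let $s\le(N-1)r$ and $n\ge1$. Then (HL) and (HI) hold for the Kronecker moduli space with the metric defined by (6.1). In particular, they hold for every Grassmannian $G(s,N)$, $0<s<N$, with the Plücker metric on $\mathcal O(1)$.*

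*Proof.* By the first equation in (6.1), we have $\|v_e\|\le1$. Equality holds only if the images of the other $N-1$ arrows fail to span $V_1$. Since $s\le(N-1)r$, this does not happen for a general representation. So Theorem 6.1(ii) applies.

For $r=1$, the moduli space parametrizes the rank $s$ quotients of $\mathcal O^N$. Equation (6.1) then defines the quotient metric, whose determinant is the Plücker metric. ∎

Finally, let $w_1,\dots,w_k$ be positive integers with sum $w$, such that no partial sum equals $jw/r$ for any $0<j<r$. Consider the quotient $M=(\mathbb P^{r-1})^k/\!/\mathrm{PGL}_r$ with respect to $\mathcal O(rw_1,\dots,rw_k)$. The Fubini–Study metrics descend to the Kempf–Ness metric on its polarization [Bu, Ma]. Let $\hat L$ be the resulting class.

**Corollary 6.3.** *If $M$ has positive relative dimension, then the inequality in (HI) holds for $\hat L$ with $\ge$ in place of $>$. Moreover, (HL) and (HI) hold for $\hat L+a(c)$ for every $c>0$.*

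*Proof.* The space $M$ is the moduli space of the quiver with $k$ sources of dimension one and parameters $rw_j$, each joined by one arrow to a sink of dimension $r$ and parameter $-w$. For a given Hermitian structure on the sink, $\varphi_h$ is smallest among contractive structures when all arrows are isometries. Minimizing over the structure on the sink shows that $\varphi_\infty$ is the Kempf–Ness weight. This weight is smooth and positively curved, so it is admissible. Apply Theorem 6.1(i) and Proposition 2.3. ∎

## Appendix A Notation and conventions

**Arithmetic Chow groups.** We write $\widehat{CH}(X)$ for the real arithmetic Chow ring of [GS1, GS2], $\deg$ for the arithmetic degree, and $\omega(x)$ for the curvature form of a class $x$. A form of type $(p,p)$ is always real, and complex conjugation acts on it by $(-1)^p$. The space $\tilde A^{p,p}(X)$ consists of these forms modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$.

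We put $dd^c=\frac i\pi\partial\bar\partial$, and we let $a(\eta)$ be the class of $(0,2\eta)$ in the notation of [GS1]. The image of $a$ is the kernel of $\widehat{CH}(X)\to CH(X)_{\mathbb R}$, and
$$\omega(a(\eta))=dd^c\eta,\qquad x\cdot a(\eta)=a(\omega(x)\eta),\qquad\deg a(\eta)=\int_{X(\mathbb C)}\eta .\tag{A.1}$$

**Metrics.** All metrics are invariant under conjugation. The *weight* of a metric on a real line bundle is $\varphi=-\log\|\cdot\|$. Adding a function $\psi$ to the weight adds $a(\psi)$ to the class.

Let $D\subset X$ be a divisor that is smooth over $\mathbb Z$. Let $\hat D$ be the class of $\mathcal O(D)$ with a smooth metric, and let $g=-\log\|1_D\|$. Then, for $z\in\widehat{CH}{}^n(X)$ [BGS, §2.3],
$$\deg(z\hat D)=\deg(z|_D)+\int_{X(\mathbb C)}g\,\omega(z).\tag{A.2}$$

**The analytic part of the conjectures.** We use the following consequence of the Kähler identities, which is the basis of the reduction to Arakelov Chow groups in [Kü].

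**(A.3)** *Let $\omega$ be a Kähler form on a compact manifold of dimension $n$, and let $m=n+1-2p\ge0$. Then multiplication by $\omega^m$ is a bijection from exact $(p,p)$-forms to exact $(n+1-p,n+1-p)$-forms. Moreover, if $\eta$ is a real $(p-1,p-1)$-form with $dd^c\eta\ne0$ and $\omega^{m+1}dd^c\eta=0$, then $(-1)^p\int\eta\,dd^c\eta\,\omega^m>0$.*
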